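\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\mI}{\boldsymbol{I}}
\newcommand{\mK}{\boldsymbol{K}}
\newcommand{\mL}{\boldsymbol{L}}
\newcommand{\mM}{\boldsymbol{M}}
\newcommand{\mS}{\boldsymbol{S}}
\newcommand{\mZ}{\boldsymbol{Z}}
\newcommand{\mPhi}{\boldsymbol{\Phi}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Exact Minor Sparsifiers for Vertex Cuts\\ and Small Minors of Large Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minors that preserve vertex connectivity between sets of terminals. We prove that every undirected graph with $k$ terminals has a minor with $O(k^4)$ edges that preserves, for all sets $A,B$ of terminals, the maximum number of vertex-disjoint paths from $A$ to $B$. Such a minor can be found in randomized polynomial time. The exact sparsifiers of Kratsch and Wahlstr\"om have polynomial size but are not minors. Chekuri and Chuzhoy (SODA 2015) left open whether small minors exist, even with a polylogarithmic loss in connectivity.

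We apply our results to treewidth. Every graph of treewidth $k$ has a minor with $O(k^3)$ edges and treewidth at least $k/4-1$. It also has a topological minor of maximum degree three with $O(k^2)$ edges and treewidth $k/\polylog k$, and this size is optimal up to logarithmic factors. The sparsifier of Chekuri and Chuzhoy has size $\widetilde O(k^4)$ and loses a polylogarithmic factor in treewidth.

The proof starts from the minor Schur complement sparsifiers of Li and Schild (FOCS 2018) and of Forster, Goranci, Liu, Peng, Sun and Ye (FOCS 2021). There, deletion and contraction are rank-one updates of the Schur complement, and most edges have little influence on it. We treat the edge weights as indeterminates and show that all but $O(k^4)$ edges have redundant influence after one of the two updates.
\end{abstract}

\tableofcontents

\section{Introduction}

A vertex sparsifier replaces a large graph by a small one that looks the same from a set $T$ of $k$ terminals. One of the most basic things to preserve is the function
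\[
\kappa_G(A,B)=\text{the maximum number of vertex-disjoint paths from $A$ to $B$ in $G$},\qquad A,B\subseteq T.
\]
By Menger's theorem, this is also the size of a minimum vertex cut between $A$ and $B$. Kratsch and Wahlstr\"om~\cite{KW20} showed that a graph on $O(k^3)$ vertices preserves all of these values, a result with many uses in kernelization. Their construction removes a vertex by turning its neighborhood into a clique. The output therefore need not be planar when the input is, and its treewidth or its minors say little about those of the input.

A sparsifier that is a \emph{minor} of the input has none of these defects. Chekuri and Chuzhoy~\cite{CC15} found a minor of size $O(k^4)$ that preserves the connectivity of \emph{two} pairs $(A_1,B_1)$ and $(A_2,B_2)$. They asked how large a minor must be to preserve $h$ pairs, singling out the case $h=\polylog k$. Their motivation was the open problem of finding a small minor that preserves all terminal cuts approximately.

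Our main result solves this problem with no approximation. A \emph{$T$-minor} is a minor in which the terminals survive as distinct vertices.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph with $n$ vertices, and let $T$ be a set of $k\ge2$ terminals. There is a $T$-minor $H$ of $G$ with at most $\binom{k+2}{4}$ edges such that
\[
\kappa_H(A,B)=\kappa_G(A,B)\qquad\text{for all }A,B\subseteq T.
\]
A randomized polynomial-time algorithm finds such an $H$ with probability at least $1-2^{-n}$.
\end{theorem}

To our knowledge, no polynomial bound was known. The theorem also covers cuts after the removal of a set $D$ of terminals, because $\kappa_{G-D}(A,B)=\kappa_G(A\cup D,B\cup D)-|D|$. It implies that every minor-closed class contains exact sparsifiers of polynomial size for its own members. At the cost of a constant factor in size, $H$ can be made a topological minor (Lemma~\ref{lem:top}).

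The size drops if we allow an additive error or prescribe only a few pairs. Call $(A,B)$ \emph{routable} if $|A|=|B|=\kappa_G(A,B)$.

\begin{theorem}\label{thm:additive}
Let $G$ and $T$ be as above and let $0<\eps<1$. There is a $T$-minor $H$ with at most $\eps^{-1}8^{1/\eps}k^3$ edges such that $\kappa_H(A,B)\ge\kappa_G(A,B)-\eps k$ for all $A,B\subseteq T$.
\end{theorem}

\begin{theorem}\label{thm:pairs}
Let $(A_1,B_1),\dots,(A_h,B_h)$ be routable pairs in $G$, with all sets of size at most $\ell$, and let $T$ be the union of these sets. In deterministic polynomial time one can find a $T$-minor with at most $6h^2\ell^2$ edges in which all $h$ pairs are routable.
\end{theorem}

Grids give the following lower bound, proved in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
In Theorem~\ref{thm:main}, $\Omega(k^2)$ edges may be necessary. In Theorem~\ref{thm:pairs}, $\Omega(h\ell^2)$ edges may be necessary for all $h,\ell\ge2$.
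\end{theorem}

For $h=\polylog\ell$, the answer to the question of Chekuri and Chuzhoy is thus $\widetilde\Theta(\ell^2)$. We do not determine the best exponent in Theorem~\ref{thm:main}, which lies between $2$ and $4$, or the best dependence on $h$ in Theorem~\ref{thm:pairs}.

Our method comes from Laplacian solvers. Li and Schild~\cite{LS18} showed that the Schur complement of a graph onto its terminals is spectrally approximated by that of a small reweighted minor. Forster et al.~\cite{FGLPSY21} built a distributed solver around this fact. Their construction measures the influence of each edge on the Schur complement, and deletes or contracts edges of small influence. Spectral approximation does not preserve connectivity. We show that an exact, algebraic version of the same measure of influence does.

\subsection{Applications to Treewidth}

Chekuri and Chuzhoy~\cite{CC15} proved that a graph of treewidth $k$ has a topological minor of maximum degree three, size $\widetilde O(k^4)$ and treewidth $\Omega(k/\polylog k)$. We improve both the loss in treewidth and the size.

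\begin{theorem}\label{thm:tw}
Let $G$ have treewidth at least $k\ge2$.
\begin{enumerate}
\item[(a)] $G$ has a minor with $O(k^3)$ edges and treewidth at least $k/4-1$.
\item[(b)] $G$ has a topological minor with $O(k^2)$ edges, maximum degree at most three, and treewidth $\Omega(k/\polylog k)$.
\end{enumerate}
\end{theorem}

We know of no earlier result that combines polynomial size with a constant-factor loss, as part~(a) does. The size in part~(b) is optimal up to logarithmic factors, because a minor of a grid with $m$ edges has treewidth $O(\sqrt m)$.

\subsection{Related Work}

\paragraph{Vertex Sparsification}
Moitra~\cite{Moi09} introduced approximate cut sparsifiers on the terminal set. Englert et al.~\cite{EGKRTT14} constructed such sparsifiers as convex combinations of minors, and Chuzhoy~\cite{Chu12} obtained constant quality by contraction. These results concern edge cuts, and contraction can destroy vertex connectivity. For exact vertex cuts, the bound of~\cite{KW20} rests on Lov\'asz's tensor proof of the two-families theorem~\cite{Lov77}. It was improved to $O(k^2)$ for acyclic digraphs by He, Li and Wahlstr\"om~\cite{HLW21}. Like these works, we end with a dimension count. The new step is to find a certificate for an edge that can be neither deleted nor contracted.

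\paragraph{Preserving Several Linkages}
Xu and Han~\cite{XH13} studied how many vertices of degree at least three are needed to support several source--sink connectivity demands. They obtained a finite bound in general and a quadratic bound for two demands. The case $h=2$ of Theorem~\ref{thm:pairs} should therefore be regarded as known in substance. Theorem~\ref{thm:tw}(b) needs only that case, and otherwise follows the construction of~\cite{CC15}. The two-pair problem for matroids was studied by Huynh and van Zwam~\cite{HZ14} and by Chen and Whittle~\cite{CW14}. Nested minimum separations, which we use in Section~\ref{sec:tight}, are a standard tool in that literature. It matters that $\kappa_G$ does not prescribe which vertex of $A$ is joined to which vertex of $B$. With prescribed pairings, minors of exponential size can be necessary~\cite{AK19}.

\paragraph{Electrical Networks}
The link between disjoint paths and determinants of the Schur complement is classical for networks in a disk~\cite{CGV96,CIM98}. Those papers also show that a disk network in which every edge removal breaks a connection has $O(k^2)$ edges. Theorem~\ref{thm:main} extends this, with a larger exponent, to all graphs. A general correspondence between ranks and vertex cuts appears in the theory of Gaussian graphical models~\cite{STD10}; Lemma~\ref{lem:det} is a version of it. For later distributed uses of spectral minors, see~\cite{ALHZG22}.

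\section{Preliminaries}

\paragraph{Graphs and minors.}
Graphs are undirected and may have loops and parallel edges. In $\kappa_G(A,B)$ the sets may overlap, a path may be a single vertex, and paths may pass through other terminals. The value $\kappa_G(A,B)$ is the largest size of a routable pair $(A',B')$ with $A'\subseteq A$ and $B'\subseteq B$. So to preserve $\kappa_G$ it suffices to preserve routability.

A $T$-minor is obtained by deleting edges, deleting non-terminals, and contracting edges that have a non-terminal end. A vertex formed from a terminal keeps that terminal's name. Disjoint paths in a $T$-minor lift to disjoint paths in $G$, so these operations never increase $\kappa$.

\begin{lemma}\label{lem:top}
Let $H$ be a $T$-minor of $G$ with $m$ edges. Then $G$ has a topological minor $H'$ that contains $T$, has at most $5m+2k$ edges, and satisfies $\kappa_H\le\kappa_{H'}\le\kappa_G$ on terminal sets.
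\end{lemma}
\begin{proof}
Mark the terminals and the ends in $G$ of the edges of $H$. In each branch set keep a minimal tree through the marked vertices. A tree with $j$ marked vertices, including all its leaves, is a subdivision of a tree with at most $2j$ vertices. There are at most $2m+k$ marks. Suppress the unmarked vertices of degree two.
\end{proof}

We call $G$ \emph{anchored} if every component contains a terminal. Deleting an edge is \emph{legal} if the graph stays anchored. Contracting an edge is \emph{legal} if it is not a loop and has a non-terminal end.

\paragraph{Schur complements with indeterminate weights.}
Let $G=(V,E)$ be anchored and let $N=V\setminus T$. Give each edge $f$ an indeterminate weight $w_f$, and work over the field $\F=\mathbb{Q}(w_f:f\in E)$. For $f=uv$ put $b_f=\one_u-\one_v$, with an arbitrary orientation. The Laplacian is $\mL=\sum_f w_fb_fb_f^\top$. For positive weights the block $\mL_{NN}$ is positive definite, so it is invertible over $\F$.

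The \emph{harmonic extension matrix} $\mPhi\in\F^{V\times T}$ is the unique matrix whose rows indexed by $T$ form the identity and for which the rows of $\mL\mPhi$ indexed by $N$ vanish. The remaining rows of $\mL\mPhi$ form the Schur complement $\mS=\mPhi^\top\mL\mPhi$.

\begin{definition}[Influence vector]
The \emph{influence vector} of an edge $f$ is $g_f=\mPhi^\top b_f\in\F^T$.
\end{definition}

Thus $g_f^\top x$ is the voltage across $f$ when the terminals are held at potentials $x$. Since $\mPhi\one=\one$, every $g_f$ lies in the hyperplane $\one^\perp$, which has dimension $k-1$. The derivatives of $\mPhi$ are supported on the rows $N$, where $\mL\mPhi$ vanishes. Hence
\begin{equation}\label{eq:derivative}
\frac{\partial\mS}{\partial w_f}=g_fg_f^\top .
\end{equation}

\paragraph{Rank-one updates.}
Fix an edge $e$. Let $\mZ\in\F^{V\times V}$ equal $\mL_{NN}^{-1}$ on $N\times N$ and zero elsewhere. Put $\psi_f=b_f^\top\mZ b_e$ for every edge $f$. The next lemma is the Sherman--Morrison formula in the form we need.

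\begin{lemma}\label{lem:update}
Each operation below changes the Schur complement and the influence vectors of the remaining edges to
\begin{equation}\label{eq:update}
\mS'=\mS+c\,g_eg_e^\top,\qquad g'_f=g_f-c\,\psi_f\,g_e,
\end{equation}
with the stated value of $c$:
\begin{enumerate}
\item adding $t$ to $w_e$, provided $1+t\psi_e\ne0$, with $c=t/(1+t\psi_e)$;
\item a legal deletion of $e$, with $c=c^-:=-w_e/(1-w_e\psi_e)$;
\item a legal contraction of $e$, with $c=c^+:=1/\psi_e$.
\end{enumerate}
If both the deletion and the contraction are legal, then $c^-$ and $c^+$ are nonzero and distinct.
\end{lemma}
\begin{proof}
Let $\mPhi_c=\mPhi-c\,\mZ b_eg_e^\top$. Using $\mPhi^\top\mL\mZ=0$ and $\mZ\mL\mZ=\mZ$, we get
\[
\mPhi_c^\top b_f=g_f-c\psi_fg_e,\qquad
(\mL\mPhi_c)_N=-c\,(b_e)_N\,g_e^\top,\qquad
\mPhi_c^\top\mL\mPhi_c=\mS+c^2\psi_e\,g_eg_e^\top .
\]
In case~1 we have $t(1-c\psi_e)=c$. So the rows $N$ of $(\mL+tb_eb_e^\top)\mPhi_c$ vanish, and $\mPhi_c$ is the new extension matrix. The Schur complement changes by $(c^2\psi_e+t(1-c\psi_e)^2)\,g_eg_e^\top=c\,g_eg_e^\top$.

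Case~2 is case~1 with $t=-w_e$. The deletion multiplies $\det\mL_{NN}$ by $1-w_e\psi_e$, so this factor is nonzero when the deletion is legal.

In case~3, $(b_e)_N\neq0$, so $\psi_e\ne0$ by positive definiteness. For $c=1/\psi_e$, the rows of $\mPhi_c$ at the two ends of $e$ are equal. The harmonic equations hold at all other non-terminals. If both ends are non-terminals, the sum of their two equations holds as well. So $\mPhi_c$ gives the extension matrix of $G/e$, and $c^2\psi_e=c$.

Finally, $1/c^+-1/c^-=1/w_e\ne0$.
\end{proof}

\section{Overview}

\paragraph{Minors from Bounded Influence}
The algorithm of~\cite{FGLPSY21}, following~\cite{LS18}, rests on two facts. First, deleting and contracting $e$ move the Schur complement along the same rank-one direction $g_eg_e^\top$. Second, the matrices $w_eg_eg_e^\top$ sum to $\mS$, so the influences $w_e\,g_e^\top\mS^\dagger g_e$ sum to less than $k$. In a large graph most edges therefore have tiny influence, and a random choice between the two operations keeps $\mS$ almost unchanged.

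On an $\ell\times\ell$ grid with its boundary as terminals, that algorithm returns a minor with $\widetilde O(\ell)$ edges. Preserving connectivity requires $\Omega(\ell^2)$ edges. Connectivity is recorded by which determinants of $\mS+\mI$ are nonzero, and an approximation can turn a small determinant into zero.

\paragraph{From Small Influence to Redundant Influence}
We replace ``small'' by ``linearly dependent''. An operation on $e$ is \emph{safe} if, after it is performed, the direction $g_eg_e^\top$ is spanned by the directions of the other edges. To first order, changes to the other weights can then imitate the lost edge. A determinant is affine along a rank-one direction, so first order is enough, and a safe operation preserves all connectivities.

\paragraph{Counting Edges with No Safe Operation}
The span in this definition depends on the edge and on the operation, so counting dimensions of symmetric matrices does not suffice. If both operations on $e$ are unsafe, each is certified by a quadratic form that vanishes on all the other updated vectors. By~\eqref{eq:update}, both updates move $g_f$ along the same line, by amounts proportional to one scalar $\psi_f$. We eliminate this scalar with a resultant. The result is a quartic form that vanishes on the influence vectors of all other edges \emph{in the current graph}, but not on $g_e$. Only $O(k^4)$ edges can have such a form.

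\paragraph{Random Deletions}
To get below $k^4$ edges, we delete a random edge whenever no operation is safe. Each such deletion lowers the dimension of the span of the matrices $g_fg_f^\top$, so there are $O(k^2)$ of them. For a fixed pair $(A,B)$, only $O(k^2)$ edges are harmful at any one of these steps. With a large constant times $k^3$ edges left, a tail bound shows that every pair loses at most $\eps k$ paths.

\section{Full Algorithm and Analysis}

\subsection{Building Blocks}

In this section and the next, $G$ is anchored.

\begin{definition}[Safe operations and critical edges]\label{def:safe}
A legal deletion or contraction of $e$ is \emph{safe} if
\[
g_eg_e^\top\in\operatorname{span}_{\F}\{g'_fg'^{\top}_f: f\ne e\},
\]
where the $g'_f$ are the influence vectors after the operation. An edge is \emph{critical} if it has no safe operation.
\end{definition}

By linear duality, a legal operation is unsafe exactly when there is a quadratic form $Q$ over $\F$ with
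\begin{equation}\label{eq:witness}
Q(g_e)=1\qquad\text{and}\qquad Q(g'_f)=0\quad\text{for all }f\ne e .
\end{equation}

A loop has $g_e=0$, so deleting it is safe. If deleting $e$ is illegal, then $e$ is a bridge with no terminal on one side. Harmonic extensions are constant across $e$ and that side, so $g_e=0$ and contracting $e$ is safe. Thus \emph{a critical edge is not a loop, and its deletion is legal}.

Theorem~\ref{thm:main} needs two lemmas, proved in Section~\ref{sec:algebra}.

\begin{lemma}\label{lem:safe}
A safe operation preserves $\kappa_G(A,B)$ for all $A,B\subseteq T$.
\end{lemma}

\begin{lemma}\label{lem:critical}
There are at most $\binom{k+2}{4}$ critical edges.
\end{lemma}

Theorem~\ref{thm:additive} needs two more, proved in Sections~\ref{sec:algebra} and~\ref{sec:tight}. Let $d(G)$ be the dimension of the span of the matrices $g_fg_f^\top$. Since $g_f\in\one^\perp$, we have $d(G)\le\binom k2$.

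\begin{lemma}\label{lem:budget}
A legal operation does not increase $d(G)$. An unsafe one decreases it.
\end{lemma}

\begin{lemma}\label{lem:needed}
Let $A,B\subseteq T$ form a routable pair. There are at most $\binom k2$ critical edges whose deletion makes $(A,B)$ unroutable.
\end{lemma}

\subsection{The Sparsification Loop and Proofs of Theorems~\ref{thm:main} and~\ref{thm:additive}}

\begin{algorithm}[ht]
\caption{$\textsc{CutMinor}(G,T,M)$}\label{alg:main}
Delete every component of $G$ that contains no terminal\;
\While{true}{
  \While{some edge has a safe operation}{perform that operation\;}
  \lIf{$|E(G)|\le M$}{\Return $G$}
  Delete a uniformly random edge of $G$\;\label{line:random}
}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:main} with $M=\binom{k+2}{4}$. When the inner loop first ends, every edge is critical. By Lemma~\ref{lem:critical} the algorithm then returns, without reaching Line~\ref{line:random}. By Lemma~\ref{lem:safe} the output preserves all connectivities.

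It remains to test safety. Each test compares the ranks of two matrices over $\F$. Let $m$ be the number of input edges. Every operation removes an edge, so at most $8m^2$ ranks are computed in total. By Cramer's rule, after scaling the columns all entries are polynomials of degree at most $2n$. Each rank is therefore witnessed by a nonzero determinant of degree at most $2nk^2$.

Substitute independent uniform integers from $\{1,\dots,2^{n+4}m^2nk^2\}$ for the weights, and use exact rational arithmetic. The weights are positive, so no denominator vanishes. By the Schwartz--Zippel lemma, all ranks are correct with probability at least $1-2^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Run Algorithm~\ref{alg:main} with exact tests and $M=\eps^{-1}8^{1/\eps}k^3$. Put $d_0=\binom k2$. In Line~\ref{line:random} every edge is critical, so the deletion is legal and unsafe. By Lemma~\ref{lem:budget}, this line is executed at most $d_0$ times.

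Fix $A,B\subseteq T$. Only these deletions can lower $\kappa(A,B)$, and each lowers it by at most one. A deletion that does so destroys any fixed largest routable pair inside $(A,B)$. By Lemma~\ref{lem:needed}, this has probability at most $d_0/M$, conditioned on the past. With $s=\lfloor\eps k\rfloor+1$, the probability of losing more than $\eps k$ paths is at most
\[
\binom{d_0}{s}\Big(\frac{d_0}{M}\Big)^s
\le\Big(\frac{3d_0^2}{sM}\Big)^s
\le\Big(\frac{k^3}{\eps M}\Big)^s
=8^{-s/\eps}\le8^{-k}.
\]
There are $4^k$ pairs, so the output has the required property with probability at least $1-2^{-k}$.
\end{proof}

\section{Safe Operations and Critical Edges}\label{sec:algebra}

\subsection{Connectivity as a Determinant}

For $A,B\subseteq T$ with $|A|=|B|$ and a $T\times T$ matrix $\mM$, define
\[
P_{A,B}(\mM)=\det\,(\mM+\mI)_{T\setminus B,\;T\setminus A}.
\]
Then $P_{A,B}(\mS)=0$ if and only if some nonzero $x\in\F^T$ vanishes on $A$ and has $(\mS+\mI)x$ supported on $B$.

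Let $\mK$ be $\mL$ with $1$ added to the diagonal entry of each terminal. For positive weights $\mK$ is positive definite, so its principal submatrices are invertible over $\F$. The vector $\mK\mPhi x$ equals $(\mS+\mI)x$ on $T$ and zero on $N$. Hence the vectors $y\in\F^V$ with $\mK y$ supported on $B$ are exactly the extensions $y=\mPhi x$ with $(\mS+\mI)x$ supported on $B$.

\begin{lemma}\label{lem:shield}
Let $B\subseteq T$ and $C\subseteq V$ with $|C|<|B|$. Suppose $U\subseteq V\setminus(B\cup C)$ has no neighbors outside $U\cup C$. Then there is a nonzero $x\in\F^T$ such that $(\mS+\mI)x$ is supported on $B$ and $\mPhi x$ vanishes on $U\cup C$.
\end{lemma}
\begin{proof}
The vectors $y$ with $\mK y$ supported on $B$ form a space of dimension $|B|$. So some nonzero $y$ in this space vanishes on $C$. The equations at the vertices of $U$ then read $\mK_{UU}\,y_U=0$, which gives $y_U=0$. Take $x=y_T$.
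\end{proof}

\begin{lemma}\label{lem:det}
Let $A,B\subseteq T$ with $|A|=|B|$. The pair $(A,B)$ is routable if and only if $P_{A,B}(\mS)\ne0$.
\end{lemma}
\begin{proof}
Suppose the pair is not routable. By Menger's theorem, some set $C$ with $|C|<|B|$ meets all paths from $A$ to $B$. Let $U$ be the set of vertices reachable from $A\setminus C$ in $G-C$. Since $A\subseteq U\cup C$, Lemma~\ref{lem:shield} gives $P_{A,B}(\mS)=0$.

Suppose the pair is routable. Extend the disjoint paths to a spanning forest in which every tree contains a terminal and at most one of the paths. Set the weights to $1$ on this forest and to $0$ elsewhere. At this point $\mL_{NN}$ and $\mK$ are invertible. The matrix $\mK^{-1}$ has one block for each tree, and all entries within a block are positive.

The submatrix $(\mK^{-1})_{A,B}$ thus has exactly one nonzero entry in each row and column, and is invertible. So no nonzero $y$ with $\mK y$ supported on $B$ vanishes on $A$. The rational function $P_{A,B}(\mS)$ is therefore nonzero at this point.
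\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:safe}]
Suppose that $(A,B)$ is unroutable after a safe operation on $e$, and write $P=P_{A,B}$. By Lemma~\ref{lem:det}, $P(\mS')=0$ identically in the remaining weights. Let $\Lambda$ be the derivative of the polynomial $P$ at $\mS'$, viewed as a linear functional on matrices.

Differentiate the identity $P(\mS')=0$ with respect to $w_f$. By~\eqref{eq:derivative}, this gives $\Lambda(g'_fg'^{\top}_f)=0$ for every $f\ne e$. Since the operation is safe, $\Lambda(g_eg_e^\top)=0$. A determinant is affine along any rank-one direction, so by~\eqref{eq:update},
\[
P(\mS)=P(\mS'-c\,g_eg_e^\top)=P(\mS')-c\,\Lambda(g_eg_e^\top)=0 .
\]
By Lemma~\ref{lem:det}, the pair was already unroutable in $G$.
\end{proof}

\subsection{A Quartic Form for Each Critical Edge}

\begin{lemma}\label{lem:quartic}
For every critical edge $e$ there is a homogeneous polynomial $R_e$ of degree four over $\F$ such that $R_e(g_e)\ne0$ and $R_e(g_f)=0$ for all $f\ne e$.
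\end{lemma}
\begin{proof}
Deleting $e$ is legal and unsafe. Let $Q^-$ be a form satisfying~\eqref{eq:witness} for the deletion. If both ends of $e$ are terminals, then $\mZ b_e=0$. In that case $g'_f=g_f$ for all $f\neq e$, and we take $R_e=(Q^-)^2$.

Otherwise contracting $e$ is also legal and unsafe. Let $Q^+$ be a form satisfying~\eqref{eq:witness} for the contraction. For $z\in\F^T$, consider the two polynomials
\[
Q^-(z-c^-t\,g_e)\qquad\text{and}\qquad Q^+(z-c^+t\,g_e)
\]
in one variable $t$. Their leading coefficients are the nonzero constants $(c^-)^2$ and $(c^+)^2$. Their coefficients of $t$ are linear forms in $z$, and their constant terms are quadratic forms in $z$.

Let $R_e(z)$ be their resultant. The resultant of $\alpha_0t^2+\alpha_1t+\alpha_2$ and $\beta_0t^2+\beta_1t+\beta_2$ is
\[
(\alpha_0\beta_2-\alpha_2\beta_0)^2-(\alpha_0\beta_1-\alpha_1\beta_0)(\alpha_1\beta_2-\alpha_2\beta_1),
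\]
so $R_e$ is homogeneous of degree four in $z$.

Let $z=g_f$ with $f\ne e$. By~\eqref{eq:update} and~\eqref{eq:witness}, both polynomials vanish at $t=\psi_f$. Hence $R_e(g_f)=0$.

Let $z=g_e$. The polynomials are now $(1-c^-t)^2$ and $(1-c^+t)^2$. They have no common root, because $c^-\ne c^+$. Hence $R_e(g_e)\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:critical}]
The matrix $(R_e(g_f))_{e,f}$, indexed by the critical edges, is diagonal with nonzero diagonal entries. The restrictions of the forms $R_e$ to $\one^\perp$ are therefore linearly independent. Quartic forms on a space of dimension $k-1$ form a space of dimension $\binom{k+2}{4}$.
\end{proof}

\subsection{The Dimension Drops at Unsafe Operations}

\begin{proof}[Proof of Lemma~\ref{lem:budget}]
For $c\in\F$, let $d_c$ be the dimension of the span of $g_eg_e^\top$ and the matrices
\[
(g_f-c\psi_fg_e)(g_f-c\psi_fg_e)^\top,\qquad f\ne e.
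\]
Let $t$ be a positive integer. The substitution $w_e\mapsto w_e+t$ is an automorphism of $\F$, so it preserves ranks. By Lemma~\ref{lem:update}, with $c=t/(1+t\psi_e)$, it maps $g_f$ to $g_f-c\psi_fg_e$. In particular, it maps $g_e$ to a nonzero scalar times $g_e$. Thus $d_c=d(G)$ for infinitely many $c$.

The inequality $d_c\le d(G)$ says that certain polynomials in $c$ vanish, so it holds for every $c$. Take $c=c^-$ or $c=c^+$, according to the operation, and let $G'$ be the resulting graph. Then $d(G')=d_c$ if the operation is safe, and $d(G')=d_c-1$ otherwise.
\end{proof}

\section{Edges Needed by a Given Pair}\label{sec:tight}

We now order the edges that matter to one routable pair. This order yields both Theorem~\ref{thm:pairs} and Lemma~\ref{lem:needed}.

\subsection{Chains of Tight Sets}

For each pair $(A,B)$ under consideration, attach a new \emph{stub} to each vertex of $A$ and another to each vertex of $B$. A stub is an element incident with just that one vertex. Let $\Omega$ consist of all edges and stubs. For $X\subseteq\Omega$, let $\lambda(X)$ count the vertices that are incident with both $X$ and $\Omega\setminus X$. The function $\lambda$ is symmetric and submodular.

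An \emph{$(A,B)$-set} is a subset of $\Omega$ that contains the stubs of $A$ and none of the stubs of $B$. By Menger's theorem, the minimum of $\lambda$ over $(A,B)$-sets is $\kappa_G(A,B)$. We call the minimizers \emph{tight}. By submodularity, tight sets are closed under union and intersection.

Let $e=uv$ be a non-loop edge and let $X\subseteq\Omega-e$. For $z\in\{u,v\}$, let $i_z\in\{0,1\}$ indicate whether $z$ is incident with $X$. Let $o_z\in\{0,1\}$ indicate whether $z$ is incident with $\Omega\setminus(X+e)$. If $\lambda_0$ is the contribution of all other vertices, then
\begin{equation}\label{eq:marginal}
\lambda(X)=\lambda_0+i_u+i_v,\qquad \lambda(X+e)=\lambda_0+o_u+o_v .
\end{equation}
We say that $X$ \emph{crosses} $e$ if $(i_u,o_u,i_v,o_v)$ is $(1,0,0,1)$ or $(0,1,1,0)$. We say that $X$ \emph{follows} $e$ if all four indicators are $1$.

\begin{lemma}\label{lem:chain}
Let $(A,B)$ be routable, and fix a maximal chain of tight sets. Suppose that deleting or contracting $e$ makes $(A,B)$ unroutable. Then the chain has two consecutive members $X_e$ and $X_e+e$. The set $X_e$ crosses $e$ in the case of deletion, and follows $e$ in the case of contraction.
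\end{lemma}
\begin{proof}
The edge $e$ is not a loop. After the operation, some $(A,B)$-set $X\subseteq\Omega-e$ has value less than $|A|$. This value is $\lambda_0+i_uo_u+i_vo_v$ for a deletion, and $\lambda_0+\max(i_u,i_v)\max(o_u,o_v)$ for a contraction. Both quantities in~\eqref{eq:marginal} are at least $|A|$.

For a deletion we get $i_uo_u+i_vo_v<\min(i_u+i_v,\,o_u+o_v)$, which forces $X$ to cross $e$. For a contraction we get $\max(i_u,i_v)\max(o_u,o_v)<\min(i_u+i_v,\,o_u+o_v)$, which forces $X$ to follow $e$. In both cases the gap is one, and $X$ and $X+e$ are tight.

The chain starts at the smallest tight set, which omits $e$, and ends at the largest, which contains $e$. Let $Z\subset Z'$ be the consecutive members with $e\in Z'\setminus Z$. The set $Z\cup(X\cap Z')$ is tight, lies between them and omits $e$. So it equals $Z$. It follows that $Z\cup((X+e)\cap Z')=Z+e$. This set is tight too, so $Z'=Z+e$. Put $X_e=Z$.

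Let $W=X\cap Z$. Both $W$ and $W+e$ are tight. By~\eqref{eq:marginal}, the equality $i_u+i_v=o_u+o_v$ holds for each of $W$, $X$ and $Z$. Enlarging a set can only raise the indicators $i$ and lower the indicators $o$. Hence $X$ and $Z$ have the same four indicators as $W$.
\end{proof}

\subsection{Preserving a Few Pairs}

We use one more consequence of submodularity. Let $X\subseteq X'$ be tight sets for the same pair. Then
\begin{equation}\label{eq:monotone}
\lambda(X\cap W)\le\lambda(X'\cap W)\qquad\text{for every }W\subseteq\Omega .
\end{equation}
Indeed, $\lambda(X)+\lambda(X'\cap W)\ge\lambda(X\cap W)+\lambda(X\cup(X'\cap W))$. The last set lies between $X$ and $X'$, so its value is at least $\lambda(X)$.

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Delete and contract edges for as long as this gives a $T$-minor in which all pairs are routable. Each test takes $h$ maximum flow computations. The final graph is simple, so at most $\binom{2h\ell}{2}\le2h^2\ell^2$ of its edges join two terminals.

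For every other edge there are pairs $\alpha$ and $\beta$ such that its deletion destroys $\alpha$ and its contraction destroys $\beta$. It suffices to show that each choice of $(\alpha,\beta)$ accounts for at most $4\ell^2$ edges.

Fix maximal chains for $\alpha$ and for $\beta$. For each edge $e$ in question, Lemma~\ref{lem:chain} gives a set $X_e$ in the first chain that crosses $e$, and a set $Y_e$ in the second that follows $e$. Put $Y'_e=\Omega\setminus(Y_e+e)$. The sets $Y'_e$ and $Y'_e+e$ are tight for the reverse of $\beta$, and $Y_e'$ also follows $e$. Define
\[
a(e)=\lambda(X_e\cap Y_e),\qquad a'(e)=\lambda(X_e\cap Y'_e).
\]
Only one end of $e$ is incident with $X_e$, while both ends are incident with $Y'_e$. So~\eqref{eq:marginal} gives
\begin{equation}\label{eq:strict}
\lambda\big((X_e+e)\cap(Y_e+e)\big)\ge a(e)+1 .
\end{equation}
The left side is at most $\lambda(X_e+e)+\lambda(Y_e+e)\le2\ell$. The same statements hold with $Y'_e$ and $a'(e)$ in place of $Y_e$ and $a(e)$. Thus $a(e),a'(e)\in\{0,\dots,2\ell-1\}$.

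Let $e\ne f$ be two such edges, named so that $X_e+e\subseteq X_f$. If $Y_e+e\subseteq Y_f$, then~\eqref{eq:monotone}, applied twice, and~\eqref{eq:strict} give
\[
a(f)\ge\lambda\big((X_e+e)\cap Y_f\big)\ge\lambda\big((X_e+e)\cap(Y_e+e)\big)>a(e).
\]
Otherwise $Y_f+f\subseteq Y_e$, so $Y'_e+e\subseteq Y'_f$, and the same argument gives $a'(f)>a'(e)$. The map $e\mapsto(a(e),a'(e))$ is therefore injective, and there are at most $4\ell^2$ such edges.
\end{proof}

\subsection{Critical Edges on a Chain}

\begin{proof}[Proof of Lemma~\ref{lem:needed}]
Fix a maximal chain for $(A,B)$. Let $e$ be a critical edge whose deletion destroys the pair, and let $X_e$ be as in Lemma~\ref{lem:chain}. We construct a quadratic form $q_e$ with
\begin{equation}\label{eq:triangular}
q_e(g_e)\ne0\qquad\text{and}\qquad q_e(g_f)=0\quad\text{for every edge }f\in X_e .
\end{equation}
If $e$ joins two terminals, the form $Q^-$ from the proof of Lemma~\ref{lem:quartic} works. Assume otherwise, so that $Q^+$ is defined.

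Let primes refer to $G\setminus e$. In that graph, let $C$ be the set of vertices incident with both $X_e$ and its complement. Since $X_e$ is tight and crosses $e$, we have $|C|=|B|-1$. Let $U$ consist of the vertices outside $C$ that are incident with $X_e$. In $G\setminus e$, every element incident with $U$ belongs to $X_e$. So $U$ is disjoint from $B$ and has no neighbors outside $U\cup C$.

Apply Lemma~\ref{lem:shield} in $G\setminus e$. We obtain $x\ne0$ such that $(\mS'+\mI)x$ is supported on $B$, and $\mPhi'x$ vanishes on $A$ and on both ends of every edge of $X_e$.

We claim that $x^\top g_e\ne0$. Otherwise~\eqref{eq:update} gives $(\mS+\mI)x=(\mS'+\mI)x$. Then $P_{A,B}(\mS)=0$, contradicting Lemma~\ref{lem:det}.

For an edge $f\in X_e$ we have $0=x^\top g'_f=x^\top g_f-c^-\psi_f\,x^\top g_e$. This expresses $\psi_f$ as a linear function of $g_f$. Define
\[
q_e(z)=Q^+\!\Big(z-\frac{c^+}{c^-}\cdot\frac{x^\top z}{x^\top g_e}\,g_e\Big).
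\]
For $f\in X_e$ we get $q_e(g_f)=Q^+(g_f-c^+\psi_fg_e)=0$. Also $q_e(g_e)=(1-c^+/c^-)^2\ne0$. This proves~\eqref{eq:triangular}.

Order the edges in question along the chain. By~\eqref{eq:triangular}, the matrix $(q_e(g_f))_{e,f}$ is triangular with nonzero diagonal entries. So the forms $q_e$ are linearly independent on $\one^\perp$, where quadratic forms have dimension $\binom k2$.
\end{proof}

\section{Implications for Treewidth}

We use the following standard fact. If $H$ has treewidth $t$ and $W\subseteq V(H)$, then $H$ has a separation $(V_1,V_2)$ with
\begin{equation}\label{eq:balanced}
|V_1\cap V_2|\le t+1,\qquad |W\setminus V_1|\le\tfrac23|W|,\qquad |W\setminus V_2|\le\tfrac23|W| .
\end{equation}
Here a separation means that $V_1\cup V_2=V(H)$ and no edge joins $V_1\setminus V_2$ to $V_2\setminus V_1$. A vertex set is \emph{well-linked} if any two of its subsets of equal size form a routable pair.

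\subsection{Losing a Constant Factor}

\begin{lemma}[Reed~\cite{Ree97}, using~\cite{ST93}]\label{lem:wl}
A graph of treewidth at least $k$ has a well-linked set of size $k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tw}(a)]
Let $T$ be a well-linked set of size $k$. Apply Theorem~\ref{thm:additive} with $\eps=1/12$ to get a $T$-minor $H$ with $O(k^3)$ edges. Let $t$ be its treewidth, and take a separation as in~\eqref{eq:balanced} with $W=T$. Choose $A\subseteq T\cap V_1$ and $B\subseteq T\cap V_2$, both of size $\lceil k/3\rceil$. Every path from $A$ to $B$ in $H$ meets $V_1\cap V_2$. Therefore
\[
t+1\ge\kappa_H(A,B)\ge\kappa_G(A,B)-\frac k{12}\ge\frac k4 .\qedhere
\]
\end{proof}

\subsection{Quadratic Size and Degree Three}

We use three published results.

\begin{lemma}[Path-of-sets theorem~\cite{CC16}]\label{lem:pos}
There is a constant $C\geq1$ such that the following holds for all sufficiently large $k$. Let $G$ have treewidth at least $k$, and let $p,r\ge3$ be integers with $p\,(r\log k)^C\le k$. Then $G$ has disjoint vertex sets $S_1,\dots,S_r$, each containing disjoint sets $A_i,B_i$ of size $p$, such that:
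\begin{enumerate}
\item in $G[S_i]$, the set $A_i$ is well-linked and the pair $(A_i,B_i)$ is routable;
\item for each $i<r$ there are $p$ paths from $B_i$ to $A_{i+1}$, and all these paths are pairwise disjoint and have no inner vertex in any $S_j$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Cut-matching game~\cite{KRV09}]\label{lem:krv}
Let $p$ be even. In each round, one player bisects $\{1,\dots,p\}$ and an opponent answers with a perfect matching across the bisection. The first player has a randomized strategy such that, with high probability, after $O(\log^2p)$ rounds the union of the matchings has at least $\frac12\min(|U|,p-|U|)$ edges leaving every set $U$.
\end{lemma}

\begin{lemma}[Degree reduction~\cite{CC15}]\label{lem:degree}
A graph of treewidth $t$ has a topological minor of maximum degree at most three and treewidth $\Omega(t/\polylog t)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tw}(b)]
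We may assume that $k$ is large. Take $r=\Theta(\log^2k)$ large enough for Lemma~\ref{lem:krv}. Let $p$ be the largest even integer allowed by Lemma~\ref{lem:pos}, so that $p=k/\polylog k$ and $rp^2\le k^2$. Contract each connecting path to one edge, and discard everything outside the sets $S_i$ and these edges.

We process $S_1,\dots,S_r$ in order while growing $p$ disjoint paths, which we call \emph{rails}. They start as the single vertices of $A_1$. At the start of round $i$ they end in $A_i$. The strategy of Lemma~\ref{lem:krv} bisects the rails, and hence splits $A_i$ into halves $A_i'$ and $A_i''$.

Apply Theorem~\ref{thm:pairs} to $G[S_i]$ with the two pairs $(A_i,B_i)$ and $(A'_i,A''_i)$. Replace $G[S_i]$ by the resulting minor, which has at most $24p^2$ edges. In this minor, choose disjoint paths for each of the two pairs. Those for $(A'_i,A''_i)$ give the opponent's matching, and we call them \emph{matching paths}. Those for $(A_i,B_i)$ extend the rails, which then continue along the connecting edges if $i<r$.

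The result is a minor $H$ of $G$ with at most $25rp^2=O(k^2)$ edges. Fix an outcome in which the game succeeds. Every vertex of $H$ lies on at most one rail and at most one matching path.

Let $t$ be the treewidth of $H$, and take a separation as in~\eqref{eq:balanced} with $W=A_1$. Let $U$ be the set of rails contained in $V_1\setminus V_2$. At most $t+1$ rails meet $V_1\cap V_2$, so $p/3-(t+1)\le|U|\le2p/3$.

Consider a matching edge that leaves $U$. Either its other rail meets $V_1\cap V_2$, or that rail lies in $V_2\setminus V_1$ and the matching path meets $V_1\cap V_2$. There are at most $r(t+1)$ edges of the first kind and at most $t+1$ of the second. Hence
\[
\tfrac12\big(p/3-(t+1)\big)\le(r+1)(t+1),
\]
which gives $t=\Omega(p/r)=k/\polylog k$.

Finally, apply Lemma~\ref{lem:degree} to $H$. This does not increase the number of edges. The result is a minor of $G$ of maximum degree at most three, and every such minor is a topological minor.
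\end{proof}

\appendix

\section{Lower Bound}\label{app:lower}

The grid example is standard and is also used in~\cite{CC15}. We include the argument.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $G$ be the $\ell\times\ell$ grid, with its $4\ell-4$ boundary vertices as terminals. The left and right columns form a routable pair, as do the top and bottom rows. Let $H$ be a $T$-minor in which both pairs are routable. Choose $\ell$ disjoint horizontal paths and $\ell$ disjoint vertical paths in $H$.

The branch sets of a horizontal path form a connected subgraph of the grid that joins the left side to the right. Those of a vertical path join the top to the bottom. By planarity these two subgraphs meet, so the two paths share a vertex of $H$. Each horizontal path thus meets all $\ell$ vertical paths, at distinct vertices. Hence $H$ has at least $\ell(\ell-1)$ edges, which proves the first claim.

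For the second claim, take $\lfloor h/2\rfloor$ disjoint copies of this grid, each with its two pairs.
\end{proof}

\end{document}
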